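\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{claim}[theo]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\lsp}{\mathfrak{sp}}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
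\DeclareMathOperator{\St}{St}

\begin{document}

\title{Definable cocycles and Milnor's conjecture in low degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Milnor's conjecture on the homology of Lie groups made discrete up to degree two, for all Lie groups. In particular, every abstract finite central extension of a connected Lie group is a covering. In degree three we prove the conjecture for all complex Lie groups and all simple groups of real rank at least two, among others, and we reduce the general case to three groups.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

In \cite{Mi}, Milnor compared a Lie group $G$ with its underlying abstract group $G^\delta$. He conjectured that the natural map
\[
\eta\colon BG^\delta\longrightarrow BG
\]
induces isomorphisms in homology and cohomology with finite coefficients. We say that the conjecture \emph{holds for $G$ up to degree $n$} if this is so in all degrees $i\le n$, for every finite abelian coefficient group. In this paper we prove it up to degree two for every Lie group, and up to degree three for most of them.

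\medskip

Milnor settled the solvable case and reduced the problem to simple groups. By work of Suslin \cite{Su}, the conjecture holds for $\SL_N(\C)$ and $\SL_N(\R)$ in a stable range. Morel \cite{Mo} has proposed an approach to complex groups by $\mathbb A^1$-homotopy theory. As far as we know it has not led to a complete published proof, and it is not used here. We refer to \cite{Du,Kn} for surveys.

In degree two, the results of Sah and Wagoner \cite{SW}, Sah \cite{Sa1}, and Dupont, Parry and Sah \cite{DPS} cover all simple groups except the ten real forms of $F_4$, $E_6$, $E_7$ and $E_8$ that are not quasi-split. In degree three the conjecture is known for $\SL_2(\R)$, $\SU(2)$ and $\SL_2(\C)$, and for various classical groups through homological stability (see \cite{Sa1,Sa3,Du}). We know of no earlier proof in degree three for a group of exceptional type.

\medskip

Degree two has also been studied in o-minimality. Hrushovski, Peterzil and Pillay \cite{HPP} showed that a topological covering of a definable group is described by a definable $2$-cocycle with finite image. Berarducci, Peterzil and Pillay \cite{BPP} then asked whether every finite central extension of a compact connected Lie group, given only as an abstract group, is a covering.

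Conversano, Onshuus and Post \cite{COP} made definable cocycles the main tool of their characterization of definable Lie groups. In their study of automorphisms, they show that a cochain which is not known to be definable must be so, because it is determined by products of commutators of bounded length. Section \ref{sec:cocycles} has a loosely similar argument in all degrees, with fillings of cycles in place of products of commutators.

\medskip

The \emph{simple factors} of a Lie algebra, or of a Lie group, are the simple ideals of a Levi subalgebra. Our results are the following.

\begin{theo}\label{two}
Milnor's conjecture holds up to degree two for every Lie group.
\end{theo}

\begin{cor}\label{covers}
Let $G$ be a connected Lie group and $1\to A\to E\to G\to 1$ a central extension of abstract groups, with $A$ finite. Then $E$ has a Lie group structure for which $E\to G$ is a covering. If $G$ is definable in an o-minimal expansion of the real field, then the extension is given by a $2$-cocycle definable in the same structure.
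\end{cor}

\begin{theo}\label{three}
Milnor's conjecture holds up to degree three for every Lie group none of whose simple factors is
\begin{itemize}
\item one of the compact algebras $\su(3)$, $\lsp(3)$, $\g_2$, $\ff_4$, or
\item one of $\su(m,1)$, $\lsp(m,1)$ with $m\ge 2$, or $\ff_{4(-20)}$.
\end{itemize}
If it holds up to degree three for $\SU(3)$, $\SU(2,1)$ and the compact group $G_2$, then it does so for every Lie group.
\end{theo}

Theorem \ref{three} applies to all complex Lie groups, all simple groups of real rank at least two, all orthogonal groups, and the compact groups $E_6$, $E_7$, $E_8$. We do not settle degree three for the algebras in the two lists.

\medskip

The proofs go as follows. In Section \ref{sec:cocycles} we show that if the mod $p$ homology of $G^\delta$ is countable, then every cocycle is cohomologous to a piecewise definable one, and this implies the conjecture. So the homology need not be computed: it is enough to prove that it is finite. In Section \ref{sec:buildings} we obtain finiteness from actions with finitely many orbits on highly connected complexes. Most of these are buildings of larger groups in which $G$ sits as a symmetric subgroup. Sections \ref{sec:two} and \ref{sec:three} use these actions to descend to groups locally isomorphic to $\SL_2(\R)$, $\SU(2)$ or $\SL_2(\C)$.

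Over algebraically closed fields, criteria in the spirit of Section \ref{sec:cocycles} go back to Friedlander, Mislin and Jardine (see \cite[Chapter 5]{Kn}). The use of buildings to study group homology is classical, and Borovoi's presentation of compact groups as amalgams \cite{Bo} is a related use in low degree.

\subsection{Notation}

Lie groups and Lie algebras are real and finite dimensional, and complex ones are regarded as real. We fix a prime $p$. Homology and cohomology have coefficients in $\Fp$ unless others are shown. If $G$ has finitely many components, then each $H_i(BG)$ is finite. This applies to all semialgebraic groups.

For a Lie algebra $\g$, let $F(\g)$ be the homotopy fibre of $\eta$ for the simply connected group with Lie algebra $\g$. It is a connected space, functorial in $\g$.

\begin{fact}[\cite{Mi}]\label{milnor}
Let $G$ be a Lie group with Lie algebra $\g$.
\begin{enumerate}
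\item The natural map from $F(\g)$ to the homotopy fibre of $BG^\delta\to BG$ is a weak equivalence.
\item If $\g$ is solvable, then $\widetilde H_*(F(\g))=0$.
\item If $G$ has finitely many components, then $\eta_*\colon H_i(G^\delta)\to H_i(BG)$ is surjective for all $i$.
\end{enumerate}
\end{fact}

By the Serre spectral sequence, the conjecture holds for $G$ up to degree $n$ as soon as $\widetilde H_i(F(\g))=0$ for all $i\le n$ and all $p$. This is what we shall prove.

\begin{fact}[\cite{Wi}]\label{wigner}
For a connected Lie group $G$, the cohomology of the complex of Borel cochains $G^i\to\Fp$ is isomorphic to $H^*(BG)$.
\end{fact}

The next fact is the only case of the conjecture for simple groups that we use. It comes from the work on scissors congruences in \cite{DS,PS,DPS,Sa3,BBD}; an account is in \cite[Chapters 8 and 9]{Du}.

\begin{fact}\label{base}
Milnor's conjecture holds up to degree three for $\SL_2(\R)$, $\SU(2)$ and $\SL_2(\C)$.
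\end{fact}

The simplices of the \emph{Tits building} of a semisimple Lie algebra are its proper parabolic subalgebras.

\begin{fact}\label{building}
Let $\g$ be semisimple of real rank $r\ge1$, with Tits building $\Delta$.
\begin{enumerate}
\item (Solomon--Tits, see \cite{AB}.) We have $\widetilde H_j(\Delta)=0$ for $j\ne r-1$. The classes of the apartments containing any given chamber form a basis of $\St=\widetilde H_{r-1}(\Delta)$.
\item (\cite{Wo,Ma}.) If $\h$ is the fixed algebra of an involution of $\g$, then the connected subgroup of $\Aut(\g)$ with Lie algebra $\h$ has finitely many orbits of simplices in $\Delta$.
\end{enumerate}
\end{fact}

\section{Definable cocycles}\label{sec:cocycles}

In this section \emph{definable} means definable in the real field, with parameters.

\begin{prop}\label{criterion}
Let $G$ be a connected definable group of matrices. Suppose that $H_i(G^\delta)$ is countable for all $i\le n$. Then for $i\le n$:
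\begin{enumerate}
\item every class in $H^i(G^\delta)$ contains a cocycle that is constant on the pieces of a countable partition of $G^i$ into definable sets;
\item $\eta_*\colon H_i(G^\delta)\to H_i(BG)$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C_i=\Fp[G^i]$ be the bar complex. Call a linear map $f\colon C_i\to C_j$ \emph{piecewise definable} if $G^i$ has a countable partition into definable sets, on each of which
\[
f[x]=a_1[f_1(x)]+\dots+a_m[f_m(x)]
\]
for fixed $a_1,\dots,a_m\in\Fp$ and definable maps $f_1,\dots,f_m$ into $G^j$. The differential is piecewise definable, and so are sums and composites of piecewise definable maps.

For $i\le n$ choose a space of cycles $Z_i\subseteq C_i$ that maps isomorphically onto $H_i(G^\delta)$. It is countable.

\begin{claim}\label{homotopy}
For $0\le i\le n$ there are linear maps $r_i\colon C_i\to Z_i$ and $h_i\colon C_i\to C_{i+1}$ such that, with $h_{-1}=0$,
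\[
\mathrm{id}-r_i=\partial h_i+h_{i-1}\partial .
\]
Moreover $h_i$ is piecewise definable, and $x\mapsto r_i[x]$ is constant on the pieces of a countable partition of $G^i$ into definable sets.
\end{claim}

\begin{proof}
Suppose that the maps have been found below degree $i$. For $x\in G^i$ put $y(x)=[x]-h_{i-1}\partial[x]$. If $i>0$, the identity in degree $i-1$ gives $\partial y(x)=r_{i-1}\partial[x]$. This element is a boundary and lies in $Z_{i-1}$, so it is zero. Thus $y(x)$ is a cycle, and there are $z\in Z_i$, $m\ge0$, $a_1,\dots,a_m\in\Fp$ and $w_1,\dots,w_m\in G^{i+1}$ with
\begin{equation}\label{filling}
y(x)-z=\partial\bigl(a_1[w_1]+\dots+a_m[w_m]\bigr).
\end{equation}

Fix $z$, $m$, the $a_k$, and one of the definable pieces on which $y$ is given by a single expression. Then \eqref{filling} is an equality between two formal sums of fixed length with fixed coefficients. It is therefore a finite Boolean combination of equalities between their terms, and so a definable condition on $(x,w_1,\dots,w_m)$.

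The sets of $x$ for which these conditions can be solved are definable, countable in number, and cover $G^i$. Enumerate them and remove from each the earlier ones. On each of the resulting sets, definable choice \cite[Chapter 6]{vdD} gives solutions $w_k(x)$ depending definably on $x$. Put $r_i[x]=z$ and $h_i[x]=\sum_k a_k[w_k(x)]$.
\end{proof}

If $c$ is any $i$-cocycle of $G^\delta$, the claim gives $c-c\circ r_i=d(c\circ h_{i-1})$. So $c\circ r_i$ is a cocycle as required in (1).

Definable sets are Borel. Hence the cohomology of Borel cochains maps onto $H^i(G^\delta)$, and Fact \ref{wigner} gives
\[
\dim H^i(G^\delta)\le\dim H^i(BG)<\infty .
\]
Now (2) follows from Fact \ref{milnor}(3).
\end{proof}

\section{Actions on buildings}\label{sec:buildings}

Throughout this section we fix $n\ge2$ and assume
\begin{equation}\tag{$*_n$}
\widetilde H_i(F(\h))=0\quad\text{for all $i<n$ and all Lie algebras $\h$.}
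\end{equation}
Put $D(\g)=H_n(F(\g))$, and call $\g$ \emph{good} if $D(\g)=0$.

\begin{lem}\label{defect}
Let $G$ be a Lie group with finitely many components and Lie algebra $\g$.
\begin{enumerate}
\item $H_i(G^\delta)$ is finite for $i<n$, and the image of $D(\g)$ has finite index in $H_n(G^\delta)$. If $G$ is connected, then $D(\g)$ maps isomorphically onto the kernel of $\eta_*\colon H_n(G^\delta)\to H_n(BG)$.
\item $D(\g)$ is the direct sum of the $D(\s)$, where $\s$ runs over the simple factors of $\g$.
\item If $D(\g)$ is finite, then $\g$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
By $(*_n)$, the Serre spectral sequence gives $H_i(G^\delta)\cong H_i(BG)$ for $i<n$, and an exact sequence
\[
H_{n+1}(G^\delta)\to H_{n+1}(BG)\to D(\g)_{\pi_0(G)}\to H_n(G^\delta)\to H_n(BG).
\]
Its first map is onto by Fact \ref{milnor}(3). This proves (1).

Let $\mathfrak r$ be the radical of $\g$. The Levi decomposition of the simply connected group gives a split fibration $F(\mathfrak r)\to F(\g)\to F(\g/\mathfrak r)$, whose fibre is acyclic by Fact \ref{milnor}(2). So the inclusion of a Levi subalgebra induces an isomorphism on $D$. Since $F$ takes direct sums to products, (2) follows from $(*_n)$ and the K\"unneth formula.

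For (3) we may now assume that $\g$ is simple and that $G=\Aut(\g)^0$, which is semialgebraic. By (1), $H_i(G^\delta)$ is finite for $i\le n$. Proposition \ref{criterion} and (1) then give $D(\g)=0$.
\end{proof}

We say that a family of subalgebras \emph{controls} $\g$ if, for finitely many members $\h$ of the family, the images of the $D(\h)$ span a subspace of finite index in $D(\g)$. The following rules are immediate from Lemma \ref{defect}, and we use them freely.
\begin{itemize}
\item A member of a controlling family can be replaced by a larger subalgebra, by its simple factors, or by a family that controls it.
\item A member that is contained in a good subalgebra of $\g$ can be discarded.
\item If every member can be discarded, then $\g$ is good.
\end{itemize}

\begin{lem}\label{action}
Let a connected Lie group $G$ act on a non-empty simplicial complex $\Delta$ with finitely many orbits of simplices. Suppose that the stabilizer of each simplex fixes it pointwise and is a closed subgroup with finitely many components. If
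\[
H_{n-1-j}\bigl(G^\delta;\widetilde H_j(\Delta)\bigr)\quad\text{is finite for $0\le j\le n-1$,}
\]
then the Lie algebras of the vertex stabilizers control $\g$.
\end{lem}

\begin{proof}
We use the two spectral sequences for the equivariant homology $H^{G^\delta}_*(\Delta)$, see \cite[Chapter VII]{Br}. The cokernel of $H_n^{G^\delta}(\Delta)\to H_n(G^\delta)$ embeds in the reduced equivariant homology of degree $n-1$. This is finite by the hypothesis and the first spectral sequence.

The second has $E^1_{s,t}=\bigoplus_\sigma H_t(G_\sigma^\delta)$, where $\sigma$ runs over representatives of the orbits of $s$-simplices. These groups are finite for $t<n$, by Lemma \ref{defect}(1). So the images of the $H_n(G_v^\delta)$, for representatives $v$ of the vertices, span a subspace of finite index in $H_n(G^\delta)$. By Lemma \ref{defect}(1) again, the same holds for the images of the $D(\g_v)$. These lie in $D(\g)$, which embeds in $H_n(G^\delta)$.
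\end{proof}

\begin{cor}\label{symmetric}
Let $\h$ be the fixed algebra of an involution of a semisimple Lie algebra $\widehat\g$ of real rank at least $n+1$. Then $\h$ is controlled by the subalgebras $\h\cap\mathfrak q$, where $\mathfrak q$ is a maximal proper parabolic subalgebra of $\widehat\g$.

In particular, a simple Lie algebra whose complexification has rank at least $n+1$ is controlled by proper subalgebras.
\end{cor}

\begin{proof}
Apply Lemma \ref{action} to the building of $\widehat\g$, using Fact \ref{building}. The action preserves types and the stabilizers are semialgebraic. For the last statement take $\widehat\g=\h\otimes\C$ with complex conjugation. No proper parabolic subalgebra contains $\h$, since $\h$ spans $\widehat\g$ over $\C$.
\end{proof}

The classical algebras have further useful embeddings. Let $\K$ be $\R$, $\C$ or $\HH$, and let $V$ be a $\K$-vector space of dimension $N$ with a non-degenerate Hermitian form $h$. We write $\uu(V)$ for the Lie algebra of its isometry group. For a non-degenerate subspace $W$ we regard $\uu(W)$ as a subalgebra, acting by zero on $W^\perp$.

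If $\K=\C$ put $\K'=\R$, and if $\K=\HH$ put $\K'=\C$. Let $I$ be a $\K'$-subspace on which $h$ is $\K'$-valued and non-degenerate. An orthogonal basis of $I$ is linearly independent over $\K$. So the isometry algebra $\uu(I)$ is a subalgebra of $\uu(W)$, where $W$ is the $\K$-span of $I$.

\begin{lem}\label{classical}
\leavevmode
\begin{enumerate}
\item If $\K=\R$ and $N\ge n+2$, then $\uu(V)$ is controlled by its proper parabolic subalgebras and the $\uu(W)$ with $W\neq V$.
\item If $\K\ne\R$ and $N\ge n+1$, then $\uu(V)$ is controlled by its proper parabolic subalgebras, the $\uu(W)$ with $W\ne V$, and the $\uu(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Corollary \ref{symmetric} to $\uu(V)\subset\lsl(V)$. The vertices of the building are the non-zero proper subspaces $W$. If $W$ is non-degenerate, its stabilizer is $\uu(W)\oplus\uu(W^\perp)$. Otherwise the stabilizer preserves the radical of $W$, and so lies in a proper parabolic subalgebra.

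(2) Write $\K=\K'\oplus j\K'$ and $h=h'+j\omega$. Then $\omega$ is a symplectic form over $\K'$. The algebra $\uu(V)$ is the fixed algebra of an involution of $\lsp(V,\omega)$, which has real rank $N$. The vertices of the building are the non-zero $\omega$-isotropic $\K'$-subspaces $I$, that is, those on which $h$ is $\K'$-valued.

If $h|_I$ is non-degenerate, the stabilizer of $I$ is $\uu(I)\oplus\uu(I^\perp)$. Otherwise the radical of $h|_I$ spans a non-zero totally isotropic $\K$-subspace. The stabilizer preserves this subspace, and so lies in a proper parabolic subalgebra.
\end{proof}

When a group acts on its own building, a smaller rank suffices. The presentation of $\St$ in the next proof is a variant of the one familiar for $\mathrm{GL}_N$ from the work of Lee and Szczarba \cite{LS}.

\begin{lem}\label{isotropic}
Suppose that $n\le3$. A simple Lie algebra $\g$ of real rank $r\ge2$ is controlled by its proper parabolic subalgebras.
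\end{lem}

\begin{proof}
Let $G$ be the group of real points of the simply connected algebraic group with Lie algebra $\g$. It is connected, and it is transitive on the pairs $(\Sigma,c)$, where $\Sigma$ is an apartment of its building $\Delta$ and $c$ is a chamber of $\Sigma$. All stabilizers below are semialgebraic. By Lemma \ref{action} it is enough to show that $H_{n-r}(G^\delta;\St)$ is finite.

There is nothing to prove if $r>n$. If $r=n$, the claim holds because the class of one apartment generates the module $\St$. We are left with $n=3$ and $r=2$.

Then $\Delta$ is a connected bipartite graph, the chambers are its edges, and the apartments are circuits. Orient the edges according to the types of their ends. Let $A$ be the $\Fp$-vector space with basis the pairs $(\Sigma,c)$. Map it onto $\St$ by sending $(\Sigma,c)$ to the cycle on $\Sigma$ in which $c$ has coefficient $1$. Let $R$ be the kernel.

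Let $v,w$ be opposite vertices, and let $Y$ be the set of edges at $v$. Each $c\in Y$ begins a unique shortest path $\gamma_c$ from $v$ to $w$. The apartments through $v$ and $w$ are the $\gamma_c\cup\gamma_{c'}$ with $c\ne c'$. Put $[c,c']=(\gamma_c\cup\gamma_{c'},c)$, let $A_{v,w}$ be the span of these elements, and let $R_{v,w}=R\cap A_{v,w}$. The image of $[c,c']$ in $\St$ is $\pm(\gamma_c-\gamma_{c'})$, with a sign depending only on $v$. So $[c,c']\mapsto c-c'$ gives an exact sequence
\begin{equation}\label{wall}
0\to R_{v,w}\to A_{v,w}\to\Fp[Y]\to\Fp\to0
\end{equation}
of modules over $L=G_v\cap G_w$.

\begin{claim}
The subspaces $R_{v,w}$ span $R$.
\end{claim}

\begin{proof}
Let $R'$ be their span, and let $A_c$ be the span of the pairs $(\Sigma,c)$ with $c$ fixed. Suppose that the edges $c\neq d$ share a vertex $v$. Given $(\Sigma,c)$, let $w$ be the vertex opposite to $v$ in $\Sigma$, so that $(\Sigma,c)=[c,c']$ for some $c'$. Modulo $R_{v,w}$ this element equals $[d,c']-[d,c]$, where the first term is omitted if $d=c'$. Hence $A_c\subseteq A_d+R'$.

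As $\Delta$ is connected, $A=A_d+R'$ for any edge $d$. But $A_d\cap R=0$ by Fact \ref{building}(1). Therefore $R=R'$.
\end{proof}

The group $L$ is transitive on $Y$ and on the basis of $A_{v,w}$. By Shapiro's lemma and Lemma \ref{defect}(1), the groups $H_0(L^\delta;A_{v,w})$, $H_1(L^\delta;\Fp[Y])$ and $H_2(L^\delta)$ are finite. So $H_0(L^\delta;R_{v,w})$ is finite, by \eqref{wall}. There are only two $G$-orbits of pairs $(v,w)$, and the claim shows that $H_0(G^\delta;R)$ is finite. Shapiro's lemma also shows that $H_1(G^\delta;A)$ is finite. The exact sequence
\[
H_1(G^\delta;A)\to H_1(G^\delta;\St)\to H_0(G^\delta;R)
\]
completes the proof.
\end{proof}

\section{The case of degree two}\label{sec:two}

A connected Lie group $G$ is generated by its one-parameter subgroups. Hence it has no non-trivial finite quotient, and $H_1(G^\delta)=0$. The exact sequence
\[
H_2(G^\delta)\to H_2(BG)\to H_1(F(\g))\to H_1(G^\delta)
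\]
and Fact \ref{milnor}(3) now give $(*_2)$. So Section \ref{sec:buildings} applies with $n=2$. One algebra needs a separate argument.

\begin{lem}\label{gtwo}
For $n=2$, the compact algebra $\g_2$ is controlled by proper subalgebras.
\end{lem}

\begin{proof}
The group $G_2$ acts irreducibly on the space $\R^7$ of imaginary octonions. It preserves the $3$-form $\varphi(x,y,z)=\langle xy,z\rangle$, and it is transitive on the orthonormal triples on which $\varphi$ vanishes.

Let $\Pi$ be the order complex of the set of subspaces of dimension at most three, other than $0$, on which $\varphi$ vanishes. All subspaces of dimension one or two occur, and each lies in a three-dimensional one that occurs. So $G_2$ has finitely many orbits of simplices, and the stabilizers are proper closed subgroups. By Lemma \ref{action} it remains to see that $\Pi$ is connected and that $H_1(\Pi)=0$.

Let $\Gamma\subset\Pi$ be the graph spanned by the subspaces of dimension one and two. It is connected. The link of each three-dimensional subspace is a connected subgraph of $\Gamma$, so $\Pi$ is connected and $H_1(\Gamma)\to H_1(\Pi)$ is onto. Any two lines lie in a plane, so $H_1(\Gamma)$ is generated by the hexagons
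\[
\langle a\rangle,\ \langle a,b\rangle,\ \langle b\rangle,\ \langle b,c\rangle,\ \langle c\rangle,\ \langle c,a\rangle
\]
with $a,b,c$ linearly independent.

The equations $\varphi(x,a,b)=\varphi(x,b,c)=\varphi(x,c,a)=0$ define a subspace of dimension at least four. Choose a solution $x\notin\langle a,b,c\rangle$. For each vertex $U$ of the hexagon, $U+\R x$ is a vertex of $\Pi$. The inclusions $U\subseteq U+\R x\supseteq\R x$ contract the hexagon in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
We show by induction on the dimension that every Lie algebra $\g$ is good for $n=2$. By Lemma \ref{defect}(2) we may assume that $\g$ is simple.

If $\g\otimes\C$ has rank at least three, Corollary \ref{symmetric} and the induction hypothesis show that $\g$ is good. If $\g$ has real rank at least two, use Lemma \ref{isotropic} instead. The remaining simple algebras are
\[
\lsl_2(\R),\ \su(2),\ \lsl_2(\C),\quad \so(5),\ \so(4,1),\ \su(3),\ \su(2,1),\quad \g_2 .
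\]
The first three are good by Fact \ref{base}. For the next four, Lemma \ref{classical} gives a controlling family whose simple factors all have smaller dimension. Here we use that $D(\su(a,b))=D(\uu(a,b))$. The last algebra is covered by Lemma \ref{gtwo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
Let $\widetilde G\to G$ be the universal covering. Pushing it out along a homomorphism $\chi\colon\pi_1(G)\to A$ gives a central extension of $G$ by $A$ that is a covering. This defines a homomorphism
\[
\Hom(\pi_1(G),A)\longrightarrow H^2(G^\delta;A).
\]
If the extension attached to $\chi$ splits abstractly, then $\chi$ extends to a homomorphism $\widetilde G\to A$, which must be trivial. So the map is injective.

By Theorem \ref{two}, its target is isomorphic to $H^2(BG;A)\cong\Hom(\pi_1(G),A)$, which is finite. Hence the map is bijective, and $E$ comes from some $\chi$.

If $G$ is definable, then by \cite[Theorem 8.5]{HPP} the extension $\widetilde G\to G$ is given by a definable $2$-cocycle with finite image in $\pi_1(G)$. Its composite with $\chi$ is a definable cocycle for $E$.
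\end{proof}

\section{The case of degree three}\label{sec:three}

The proof of Theorem \ref{two} establishes $(*_3)$, so from now on $n=3$.

\begin{proof}[Proof of Theorem \ref{three}]
By Lemma \ref{defect}(2), the first assertion amounts to showing that every simple algebra outside the two lists is good.

\begin{claim}\label{orthogonal}
The algebras $\so(m)$ and $\so(m,1)$ are good.
\end{claim}

\begin{proof}
We use induction on the dimension $N$ of the quadratic space. For $N\le4$ all simple factors are covered by Fact \ref{base}. For $N\ge5$ apply Lemma \ref{classical}(1). The simple factors of a proper parabolic subalgebra of $\so(m,1)$ are those of $\so(m-1)$.
\end{proof}

Now let $\g$ be simple of real rank at least two. Applying Lemma \ref{isotropic} repeatedly, we see that $\g$ is controlled by the simple factors of real rank at most one of its parabolic subalgebras. These factors can be read from the Satake diagram \cite[Chapter X]{He}. They are all isomorphic to some $\so(m)$ or $\so(m,1)$, with the following possible exceptions.
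\begin{enumerate}
\item[(a)] If $\g$ is $\su(a,b)$ or $\lsp(a,b)$ with $a>b\ge2$, the simple factors of $\uu(W)$, for $W$ of signature $(a-b,0)$ or $(a-b+1,1)$.
\item[(b)] If $\g=\so^*(4k+2)$ with $k\ge2$, the standard subalgebra $\so^*(6)$.
\item[(c)] If $\g=\ee_{6(-14)}$, a factor $\su(5,1)$.
\end{enumerate}
These are exactly the cases where the restricted root system is not reduced. In all other cases $\g$ is good, by Claim \ref{orthogonal}.

In particular $\lsl_k(\R)$, $\lsl_k(\C)$, $\lsl_k(\HH)$ and all $\so(a,b)$ are good. So are all real forms of $B_2$ and of $D_4$, as well as $\su(4)\cong\so(6)$ and $\su(2,2)\cong\so(4,2)$. Case (b) follows, since $\so^*(6)$ lies in a subalgebra $\so^*(8)\cong\so(6,2)$.

\begin{claim}\label{unitary}
Let $V$ be a Hermitian space over $\C$ or $\HH$. Then $\uu(V)$ is controlled by the subalgebras $\uu(I)$, where $I$ is a complex subspace of dimension three on which $h$ is complex-valued and non-degenerate.
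\end{claim}

\begin{proof}
We treat $\C$ first and then $\HH$, each by induction on $N=\dim V$. For $N\le2$ the algebra $\uu(V)$ is good. For $N\ge4$ apply Lemma \ref{classical}(2). The simple factors of a proper parabolic subalgebra are algebras $\lsl_k(\K)$, which are good, and factors of some $\uu(W)$ with $W\ne V$. The other members of the controlling family are orthogonal algebras if $\K=\C$, and complex unitary algebras if $\K=\HH$. So the induction applies. For $N=3$ and $\K=\C$ there is nothing to prove.

It remains to consider $\uu(V)=\lsp(3)$ or $\lsp(2,1)$. In both cases $\uu(V)\oplus\su(2)$ is the fixed algebra of an involution of the split algebra $\ff_{4(4)}$, see \cite{Be}. As $\ff_{4(4)}$ has real rank four, Corollary \ref{symmetric} shows that $\uu(V)\oplus\su(2)$ is controlled by simple subalgebras lying in proper parabolic subalgebras of $\ff_{4(4)}$.

Each such subalgebra embeds in a split simple algebra of dimension at most $21$. Since $\uu(V)$ has dimension $21$ and is not split, none of them is isomorphic to $\uu(V)$. Projecting to the first summand, we conclude that $\uu(V)$ is controlled by proper simple subalgebras $\s$.

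The complexification of such an $\s$ is a proper subalgebra of $\lsp_6(\C)$. The types $G_2$, $A_3$ and $B_3$ have no non-trivial symplectic representation of dimension six. So its type is $A_1$, $A_1\times A_1$, $B_2$ or $A_2$. In the first three cases $\s$ is good. In the last, $V$ is the sum of a three-dimensional complex representation $I$ and its dual, and $I$ is $\omega$-isotropic. By the description of stabilizers in the proof of Lemma \ref{classical}(2), either $h|_I$ is non-degenerate and $\s\subseteq\uu(I)$, or $\s$ lies in a proper parabolic subalgebra of $\uu(V)$. The latter has only simple factors $\su(2)$, and so is good.
\end{proof}

Suppose that a subspace $I$ as in the claim can be enlarged, by a vector orthogonal to it, to a complex subspace of signature $(4,0)$ or $(2,2)$. Then $\uu(I)$ lies in a good subalgebra and can be discarded. This is always possible when $V$ is positive definite of dimension at least four. Hence $\su(m)$ and $\lsp(m)$ are good for $m\ge4$.

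In case (a), we only need the subspaces $I$ that lie in some $W$ of signature $(a-b+1,1)$. If $I$ has signature $(2,1)$, we can add a negative vector because $b\ge2$. If it has signature $(3,0)$, then $a\ge b+2\ge4$, and we can add a positive vector. So case (a) is settled.

For the algebras of type $E$ we use the following observation.

\begin{claim}\label{typeE}
Let $\g$ be a real form of $E_6$, $E_7$ or $E_8$ with a compact Cartan subalgebra $\mathfrak t$. A subalgebra corresponding to an $A_2$ subsystem of the roots of $\mathfrak t$ is contained in a good subalgebra.
\end{claim}

\begin{proof}
All $A_2$ subsystems are conjugate under the Weyl group, so each lies in a closed subsystem of type $D_4$. Complex conjugation sends every root of $\mathfrak t$ to its negative. Hence this subsystem defines a real form of $D_4$ inside $\g$.
\end{proof}

In case (c), the centralizer $\mathfrak z$ of $\su(5,1)$ in $\g$ is a real form of $A_1$. By Claim \ref{unitary}, $\su(5,1)$ is controlled by subalgebras $\su(I)$. Each of them is normalized by a compact Cartan subalgebra of $\su(5,1)$. Adding a compact Cartan subalgebra of $\mathfrak z$ gives one of $\g$, for which $\su(I)$ corresponds to an $A_2$ subsystem. By Claim \ref{typeE}, $\ee_{6(-14)}$ is good. We have now covered all simple algebras of real rank at least two.

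Next take the compact algebras $\g=\ee_6,\ee_7,\ee_8$, in this order, and apply Corollary \ref{symmetric} to $\g\subset\g\otimes\C$. The intersection of $\g$ with a parabolic subalgebra is the centralizer of a toral subalgebra. Its simple factors correspond to root subsystems of type $A$, of type $D$, or of a smaller type $E$. All of them are already known to be good, except those of type $A_2$, which are discarded by Claim \ref{typeE}. So $\g$ is good.

The simple algebras of real rank zero or one that we have not treated are precisely those in the two lists. This proves the first assertion.

\medskip

Finally, suppose that $\su(3)$, $\su(2,1)$ and $\g_2$ are good. By Claim \ref{unitary}, so are $\lsp(3)$, $\su(m,1)$ and $\lsp(m,1)$. The two remaining algebras are real forms of $F_4$, and by Corollary \ref{symmetric} each is controlled by proper subalgebras. The simple factors of these subalgebras have dimension less than $52$, so they are among the algebras already shown to be good. Hence every Lie algebra is good.
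\end{proof}

\section{Further comments}

If $G$ is a simply connected Lie group, then $BG$ is $3$-connected. So Theorem \ref{two} and the universal coefficient theorem show that the Schur multiplier $H_2(G^\delta;\Z)$ is divisible. If the simple factors of $G$ avoid the lists in Theorem \ref{three}, then it is uniquely divisible, and $H_3(G^\delta;\Z)$ is divisible.

\medskip

Proposition \ref{criterion} and Corollary \ref{symmetric} are valid in every degree. Suppose that Milnor's conjecture is known up to degree $n-1$ for all Lie groups. Then to obtain it up to degree $n$, it is enough to show that $H_n(G^\delta;\Fp)$ is countable, for each $p$, for the finitely many adjoint simple groups $G$ whose complexification has rank at most $n$.

\medskip

In degree two we reached $\SU(3)$ and $\SU(2,1)$ through a building of rank three, and $G_2$ through a complex of dimension two. These complexes are not connected enough for degree three, and we have not found substitutes. By Theorem \ref{three}, these three groups are all that is missing in that degree.

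\end{document}
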